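\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=30truemm]{geometry}

\title{Deformation invariance of the Shafarevich dimension for open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}

\newcommand{\wV}{\widetilde{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\begin{abstract}
We prove that the Shafarevich dimension of smooth quasi-projective varieties is constant in log smooth families, with no linearity or residual finiteness assumption on the fundamental group. We also prove a version for flat families of normal projective varieties.
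\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
All varieties are irreducible, quasi-projective and defined over $\mathbb{C}$.

The Shafarevich dimension $\gamma(V)$ of a normal variety $V$, also called the $\Gamma$-dimension, measures how much of $V$ is seen by its fundamental group.
It is the codimension of the largest subvariety through a very general point whose normalization contributes only a finite subgroup to $\pi_{1}(V)$.
This invariant goes back to Campana \cite{campana} and Koll\'ar \cite{kollar93}, \cite{kollar95}.
When $\gamma(V)=\dim V$, the fundamental group is called generically large, or big.
Subvarieties can appear and disappear when the complex structure moves, so it is not clear from the definition how $\gamma$ behaves in families.
De Oliveira, Katzarkov and Ramachandran \cite{okr} conjectured that generic largeness persists under small deformations of a projective manifold.
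A stronger conjecture predicts that $\gamma$ is a deformation invariant of compact K\"ahler manifolds (see \cite{claudon} and \cite{dmw}).

Many varieties with generically large fundamental group are not compact, for instance hypersurface complements and moduli spaces.
For such varieties the boundary has to be deformed along with the variety, and the problem takes the following form.

\begin{conj}\label{conjmain}
Let $f\colon (X,D)\to B$ be a log smooth projective family over a connected complex manifold, and put $V_{b}=X_{b}\setminus D_{b}$.
Then $\gamma(V_{b})$ does not depend on $b\in B$.
\end{conj}

Log smooth families are recalled in Definition \ref{defnlogsmooth}.
The closest results in the literature concern the case $D=0$:
\begin{itemize}
\item
for surfaces, the invariance follows from a theorem of Siu (see \cite{claudon}),
\item
Claudon \cite{claudon} proved it for certain families of K\"ahler threefolds, and
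\item
Deng, Mese and Wang \cite{dmw} proved that generic largeness persists under small deformations of a projective manifold carrying a big complex local system.
\end{itemize}

We settle the problem for every boundary and every fundamental group.

\begin{thm}\label{thminv}
Conjecture \ref{conjmain} is true.
In particular, if one of the varieties $V_{b}$ has generically large fundamental group, then all of them do.
\end{thm}

Over an algebraic base we can say more.
The fundamental group of the fiber may be replaced by its image under any homomorphism defined on the fundamental group of the total space (see Definition \ref{defngamma}), and compact fibers may have arbitrary normal singularities.

\begin{thm}\label{thmfamily}
Let $f\colon X\to B$ be a projective morphism of varieties with connected fibers.
Assume one of the following:
\begin{enumerate}
\item
$(X,D)\to B$ is a log smooth family and $V=X\setminus D$, or
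\item
$f$ is flat with normal fibers and $V=X$.
\end{enumerate}
Let $\rho\colon\pi_{1}(V)\to\Gamma$ be a homomorphism to any group, and let $\rho_{b}$ be its pullback to $\pi_{1}(V_{b})$.
Then $\gamma(V_{b},\rho_{b})$ does not depend on $b\in B$.
\end{thm}

\begin{cor}\label{corsing}
The Shafarevich dimension is constant in every flat projective algebraic family of normal varieties which is a topological fiber bundle.
\end{cor}

These statements are deduced from a weak Lefschetz theorem for open curves.
Theorems of this type, due to Nori \cite{nori} and Napier--Ramachandran \cite{nr}, concern compact subvarieties with positive normal bundle.
A curve in a fiber of $f$ never has positive normal bundle in $X$, so we need a statement under a nefness assumption.
The logarithmic normal bundle is defined in Definition \ref{defnnormal}.

\begin{thm}\label{thmnef}
Let $X$ be a smooth projective variety, $D$ a simple normal crossing divisor, and $V=X\setminus D$.
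Let $\rho\colon\pi_{1}(V)\to\Gamma$ be generically large.
Let $g\colon C\to X$ be a non-constant morphism from a smooth projective curve such that
\begin{itemize}
\item
$g(C)\not\subset D$, and
\item
the logarithmic normal bundle $N_{g}$ is nef.
\end{itemize}
Then the image of $\pi_{1}(g^{-1}(V))$ in $\Gamma$ is infinite.
\end{thm}

The curve in Theorem \ref{thmnef} is not required to move or to pass through a general point.
As in \cite{nr}, we compare sections of a line bundle on a covering space with their formal expansions along a lift of the curve.
We first show that the bounded sections of one fixed line bundle generate jets of all orders at a very general point of the covering.
This uses the cutting-down method of Angehrn--Siu \cite{as}, which was applied to coverings of compact manifolds by Takayama \cite{takayama} (see also Eyssidieux \cite{eyssidieux}).
For an open variety, the centers to be cut down may run into the boundary in a transcendental way.
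We therefore work only with their germs, and use algebraic sections when a germ is not algebraic and monodromy when it is.
A Wronskian argument, modelled on the classical bound for the weights of Weierstrass points, then shows that a positive proportion of all jets is generated at {\em every} point.
This is impossible along a lifted curve with finite monodromy and nef logarithmic normal bundle.

The proof uses a projective compactification of the total space.
It does not cover non-projective K\"ahler families.

Section \ref{sec2} contains definitions, a specialization lemma and basic facts on bounded sections.
The results above are proved in Section \ref{sec3}, which ends with two examples concerning the hypotheses of Theorem \ref{thmfamily}.

\section{Preliminaries}\label{sec2}

Subvarieties are closed and irreducible.
We omit base points, since only conjugacy classes of subgroups will matter.
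We often use the fact that, for a dominant morphism $Z'\to Z$ of normal varieties, the image of $\pi_{1}(Z')$ has finite index in $\pi_{1}(Z)$ (see \cite[Chapter 2]{kollar95}).

\begin{defn}[Log smooth family]\label{defnlogsmooth}
A {\em log smooth projective family} $f\colon(X,D)\to B$ consists of a smooth projective morphism $f$ with connected fibers and a divisor $D=\sum D_{i}$ such that every non-empty intersection of $k$ of the $D_{i}$ is smooth over $B$ and of codimension $k$ in $X$.
\end{defn}

For such a family, $X\setminus D\to B$ is a topological fiber bundle.

\begin{defn}[Logarithmic normal bundle]\label{defnnormal}
Let $D$ be a simple normal crossing divisor on a smooth variety $X$, and let $g\colon C\to X$ be a non-constant morphism from a smooth projective curve with $g(C)\not\subset D$.
The tangent direction of $C$ at the generic point extends to a unique line subbundle of $g^{*}T_{X}(-\log D)$.
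The quotient bundle is denoted by $N_{g}$.
\end{defn}

The formation of $N_{g}$ commutes with finite covers of $C$.

Let $V$ be a normal variety and $\rho\colon\pi_{1}(V)\to\Gamma$ a homomorphism.
A subvariety $Z\subset V$ with normalization $Z^{\nu}$ is {\em $\rho$-finite} if the image of $\pi_{1}(Z^{\nu})$ in $\Gamma$ is finite.
This can be tested on any normal variety dominating $Z$.

\begin{thm}[{\cite[Theorem 4.1]{kollar93}, \cite[Theorem 3.6]{kollar95}}]\label{thmsh}
There are a dominant rational map $\sh\colon V\dashrightarrow S$ with irreducible general fibers and a countable union $\Sigma$ of proper subvarieties of $V$, containing the indeterminacy locus, with the following property.
A subvariety $Z\not\subset\Sigma$ is $\rho$-finite if and only if $\sh(Z)$ is a point.
If $V$ is projective, then $\sh$ restricts to a proper morphism between dense open subsets of $V$ and $S$.
\end{thm}

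We take $S$ smooth and projective.

\begin{defn}[Shafarevich dimension]\label{defngamma}
We put $\gamma(V,\rho)=\dim S$ and $\gamma(V)=\gamma(V,{\rm id})$.
We say that $\rho$ is {\em generically large} if $\gamma(V,\rho)=\dim V$.
\end{defn}

Thus $\dim V-\gamma(V,\rho)$ is the largest dimension of a $\rho$-finite subvariety through a very general point.
When $\rho$ is generically large, all positive-dimensional $\rho$-finite subvarieties are contained in $\Sigma$.

The next lemma is the usual specialization argument.
We include it because $V$ need not be compact.

\begin{lem}\label{lemspecial}
If $\rho$ is not generically large, then every point $x\in V$ lies on a positive-dimensional $\rho$-finite subvariety.
\end{lem}

\begin{proof}
Let $G\subset V\times S$ be the closure of the graph of $\sh$.
Over a dense open set $S^{\circ}\subset S$, the fibers of $G\to S$ are irreducible of some dimension $d>0$.
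Choose a smooth curve $T$ and a morphism $T\to G$ which sends a point $0\in T$ to a point over $x$, and whose image contains a point of $(V\setminus\Sigma)\times S^{\circ}$.
There is a unique irreducible component of $G\times_{S}T$ dominating $T$, and it contains the tautological section.
Let $W$ be its normalization.
Then $W$ is finite over $V\times T$.
For all but countably many $t\in T$, the fiber $W_{t}$ is normal and each of its components dominates a $\rho$-finite subvariety.

Let $Z$ be an irreducible component of $W_{0}$ containing a point over $x$.
Its image in $V$ has dimension $d$.
Let $Z^{\circ}\subset Z$ be the dense open set where $W$ and $(W_{0})_{\rm red}$ are smooth.
Along $Z^{\circ}$ the map $W\to T$ has the local form $t=z^{e}$.
Take a finite connected graph $K\subset Z^{\circ}$ whose loops generate $\pi_{1}(Z^{\circ})$, and a tubular retraction $r$ onto $Z^{\circ}$.
For small $t\neq0$, the map $W_{t}\cap r^{-1}(K)\to K$ is a covering of degree $e$.
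Hence the loops in a finite index subgroup of $\pi_{1}(Z^{\circ})$ can be pushed into $W_{t}$.
It follows that $\pi_{1}(Z^{\circ})$ has finite image in $\Gamma$.
\end{proof}

For the rest of this section, $X$ is a smooth projective variety of dimension $n\geq1$, $D$ is a simple normal crossing divisor with canonical section $s_{D}$, and $V=X\setminus D$.
Given $\rho\colon\pi_{1}(V)\to\Gamma$, let
$$p\colon\wV\to V$$
be the Galois covering associated to ${\rm Ker}\,\rho$.
It carries a complete K\"ahler metric, namely the pullback of a metric of Poincar\'e type.
We fix a very ample divisor $A$ such that $A-K_{X}-nD$ is ample, and we give $\cO_{X}(A)$ a Fubini--Study metric.
All norms on $\wV$ are pulled back from smooth metrics on $X$.

For $x\in\wV$, let $\delta(x)$ be the minimum of $1$ and the distance from $p(x)$ to $D$.
Then $|s_{D}|=O(\delta)$.
A coordinate ball about $p(x)$ of radius comparable to $\delta(x)$ lies in $V$, so it lifts to a ball about $x$.

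\begin{defn}[Bounded sections and weights]
Let $R_{m}$ be the space of bounded holomorphic sections of $p^{*}\cO_{X}(mA)$.
A {\em weight} is a function
$$\varphi=\sum_{i}c_{i}\log\Bigl(\sum_{j}|\sigma_{ij}|^{2}\Bigr),\qquad c_{i}\in\mathbb{R}_{\geq0},\quad 0\neq\sigma_{ij}\in R_{m_{i}},$$
where the sums are finite.
The expression is part of the data, and $\deg\varphi=\sum c_{i}m_{i}$.
\end{defn}

The space $R_{m}$ contains $H^{0}(X,\cO_{X}(mA))$ and is preserved by the deck transformations.
We have $R_{m}R_{m'}\subset R_{m+m'}$.

A weight $\varphi$ is bounded from above.
It defines the formal product $\prod\mathfrak{a}_{i}^{c_{i}}$ of the ideals $\mathfrak{a}_{i}=(\sigma_{ij})_{j}$.
Log discrepancies of $\varphi$, and the terms klt and lc, refer to this product; they are computed on a log resolution over a neighborhood of the point in question.
We write $\cJ(\varphi)$ for the multiplier ideal and $\Nklt(\varphi)$ for its zero set (see \cite[Chapter 9]{lazarsfeld}).

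We use the following form of the $L^{2}$ existence theorem.

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{demailly}}]\label{thml2}
Let $(M,\omega)$ be a K\"ahler manifold of dimension $n$ which admits a complete K\"ahler metric.
Let $L$ be a Hermitian line bundle and $\varphi$ a quasi-plurisubharmonic function with $i\Theta(L)+i\partial\bar{\partial}\varphi\geq\omega$.
If $v$ is a $\bar{\partial}$-closed $L$-valued $(n,1)$-form with $\int|v|^{2}e^{-\varphi}<\infty$, then $v=\bar{\partial}w$ for some $w$ with $\int|w|^{2}e^{-\varphi}<\infty$.
\end{thm}

\begin{lem}\label{leminterp}
Let $m\geq0$ be an integer and $\varphi$ a weight of degree at most $m$.
\begin{enumerate}
\item
Let $x$ be an isolated point of $\Nklt(\varphi)$.
Every germ $u$ at $x$ of a section of $p^{*}\cO_{X}((m+1)A)$ is congruent modulo $\cJ(\varphi)_{x}$ to an element of $R_{m+1}$ which vanishes on $\Nklt(\varphi)\setminus\{x\}$.
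\item
Let $x\notin\Nklt(\varphi)$.
There is an element of $R_{m+n+1}$ which is non-zero at $x$ and vanishes on $\Nklt(\varphi)$ and on $p^{-1}(p(x))\setminus\{x\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $L=mA+(A-K_{X}-nD)$, with a metric of positive curvature on the second summand.
Then Theorem \ref{thml2} applies to $p^{*}L$ and $\varphi$, where $\omega$ is the pullback of that curvature form.
Regard $u'=u/s_{D}^{n}$ as an $L$-valued $n$-form.
Let $\chi$ be a cut-off function equal to $1$ near $x$, with small compact support which meets $\Nklt(\varphi)$ only in $x$.
Solve $\bar{\partial}w=\bar{\partial}(\chi u')$ with $\int|w|^{2}e^{-\varphi}<\infty$, and put $\tau=\chi u'-w$.
Near $\Nklt(\varphi)$, the form $w$ is holomorphic and belongs to $\cJ(\varphi)$.
So the holomorphic section $s_{D}^{n}\tau$ has the required germs.
Since $\varphi$ is bounded from above, $\tau$ is square integrable.
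The mean value inequality gives $|\tau|=O(\delta^{-n})$, so $s_{D}^{n}\tau$ is bounded.

(2) Let $a_{1},\dots,a_{q}$ be a basis of the sections of $\cO_{X}(A)$ vanishing at $p(x)$.
The weight $\varphi+n\log\sum|a_{j}|^{2}$ has non-klt locus $\Nklt(\varphi)\cup p^{-1}(p(x))$, in which $x$ is isolated.
Apply (1) to this weight.
\end{proof}

Finally, we bound the order of vanishing of a bounded section along a whole fiber of $p$.

\begin{lem}\label{lemlelong}
Let $M$ be a divisor on $X$ and $\sigma\neq0$ a bounded holomorphic section of $p^{*}\cO_{X}(M)$.
Let $y\in V$.
If $\sigma$ vanishes to order at least $e$ at every point of $p^{-1}(y)$, then $e\leq M\cdot A^{n-1}$.
\end{lem}

\begin{proof}
Let $u$ be the upper semicontinuous regularization of the function
$$z\longmapsto\sup_{x\in p^{-1}(z)}\log|\sigma(x)|^{2}$$
on $V$.
It is bounded from above and satisfies $i\Theta(M)+i\partial\bar{\partial}u\geq0$.
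Hence it extends across $D$ and defines a closed positive current $T$ in the class $c_{1}(M)$.
Choose a coordinate ball in $V$ centered at $y$, and apply the Schwarz lemma on all of its lifts.
We get $u(z)\leq e\log|z|^{2}+O(1)$.
So the Lelong number of $T$ at $y$ is at least $e$.
As $A$ is very ample, every Lelong number of $T$ is at most its degree $M\cdot A^{n-1}$.
\end{proof}

\section{Proof of Theorems \ref{thmnef}, \ref{thmfamily}, \ref{thminv} and Corollary \ref{corsing}}\label{sec3}

We keep the notation $X$, $D$, $V$, $p$, $A$ and $R_{m}$ until the end of the proof of Theorem \ref{thmnef}.
For $x\in\wV$, let $h_{x}(l)$ be the dimension of the space of $l$-jets at $x$ of elements of $R_{3}$.
Most of the work lies in the following estimate.

\begin{lem}\label{lemjets}
Suppose that $\rho$ is generically large.
Then there is an integer $\lambda>0$ such that
$$h_{x}(\lambda k)>\frac{1}{2}\binom{n+k}{n}$$
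for every $x\in\wV$ and every $k\geq1$.
\end{lem}

\begin{proof}
Let $\Sigma\subset V$ be as in Theorem \ref{thmsh}.
We call $x\in\wV$ {\em good} if $p(x)\notin\Sigma$.
The proof has four steps.

\begin{step}\label{step1}
Let $Z$ be an irreducible analytic germ of dimension $d>0$ at a good point $x$.
We claim that
\begin{equation}\label{eqgrowth}
\lim_{m\to\infty}\frac{\dim(R_{m}|_{Z})}{m^{d}}=\infty,
\end{equation}
where the dimensions are allowed to be infinite.

Let $Y\subset V$ be the Zariski closure of the germ $p(Z)$.
It is irreducible.
If $\dim Y>d$, then the restriction of $H^{0}(X,\cO_{X}(mA))$ to $Z$ has the same dimension as its restriction to $Y$.
This dimension grows at least like $m^{d+1}$, and \eqref{eqgrowth} follows.

Suppose that $\dim Y=d$.
Then $Z$ is a branch of an irreducible component $\widetilde{Y}$ of $p^{-1}(Y)$.
The normalization of $\widetilde{Y}$ is a connected component of $Y^{\nu}\times_{V}\wV$.
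Since $x$ is good, $Y$ is not $\rho$-finite, so this component is an infinite covering of $Y^{\nu}$.
Thus $\widetilde{Y}$ contains infinitely many points of $p^{-1}(p(x))$.
By Lemma \ref{leminterp} (2) with $\varphi=0$, the space $R_{m}|_{\widetilde{Y}}$ is infinite-dimensional for all $m\geq n+1$.
By the identity theorem, so is $R_{m}|_{Z}$.
\end{step}

\begin{step}\label{step2}
Let $P$ be a non-empty finite set of good points.
We claim that $R_{2}$ separates $P$, that is, its elements take arbitrary values on $P$.
By induction on the cardinality of $P$, it suffices to find an element of $R_{2}$ which is non-zero at exactly one point of $P$.

Let $\mathcal{W}$ be the set of weights of degree less than $1$ which are non-klt at every point of $P$ and lc at some point of $P$.
This set is not empty.
Indeed, by \eqref{eqgrowth} with $d=n$, for large $m$ there is $0\neq\sigma\in R_{m}$ vanishing to order at least $2nm$ at every point of $P$.
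The weight $\frac{1}{2m}\log|\sigma|^{2}$ is non-klt on $P$, and we multiply it by the largest of its lc thresholds at the points of $P$.

For $\varphi\in\mathcal{W}$, let $P(\varphi)\subset P$ be the set of points where $\varphi$ is lc, and let $N(\varphi)$ be the germ of $\Nklt(\varphi)$ along $P(\varphi)$.
We regard $N(\varphi)$ as an analytic subgerm of $(\wV,P)$.
Such subgerms satisfy the descending chain condition.
Choose $\varphi\in\mathcal{W}$ so that $N=N(\varphi)$ is minimal.
If some point of $P(\varphi)$ is isolated in $\Nklt(\varphi)$, then Lemma \ref{leminterp} (1) gives the required element of $R_{2}$.
So we assume that there is no such point, and we derive a contradiction.

For each $y\in P(\varphi)$, take a log resolution $\mu$ of $\varphi$ and $\fm_{y}$ over a neighborhood of $y$.
Since $y$ is not isolated in $N$, there is a prime divisor $E_{y}$ of log discrepancy $0$ which meets $\mu^{-1}(y)$ and is not contained in it.
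It maps into $N$, and it crosses a component $G_{y}$ of the divisor $\mu^{-1}(y)$.
Let $a$ be the largest of the log discrepancies of the divisors $G_{y}$.
Fix an integer $b>0$ with
\begin{equation}\label{eqdegree}
\deg\varphi+\frac{a+1}{b}<1.
\end{equation}

Let $Z$ be a component of $N$ of maximal dimension $d>0$, and let $I_{N}$ be the reduced ideal of $N$.
The conditions
\begin{equation}\label{eqvanish}
\sigma\in I_{N,y}+\fm_{y}^{bm}\qquad\text{for all }y\in P(\varphi)
\end{equation}
define a subspace of $R_{m}$ of codimension $O(m^{d})$.
By \eqref{eqgrowth}, for some $m\geq n+2$ there is $\sigma\in R_{m}$ which satisfies \eqref{eqvanish} and does not vanish identically on $Z$.

By Lemma \ref{leminterp} (2), the elements of $R_{n+2}$ vanishing on $\Nklt(\varphi)$ have no other common zero.
The ideal sheaf they generate is coherent, so finitely many of them cut out $N$ near $P(\varphi)$.
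Multiply these by a power of a section of $\cO_{X}(A)$ with no zero on $p(P)$.
We obtain $\tau_{1},\dots,\tau_{q}\in R_{m}$ which cut out $N$ near $P(\varphi)$.
Put
$$\psi=\frac{a+1}{bm}\log\Bigl(|\sigma|^{2}+\sum_{j}|\tau_{j}|^{2}\Bigr).$$
The germ $N'$ of $\{\psi=-\infty\}$ along $P(\varphi)$ is contained in $N$ and does not contain $Z$.

For $y\in P(\varphi)$, let $v$ be the monomial valuation along a component of $E_{y}\cap G_{y}$ with values $bm$ and $1$ on the local equations of $E_{y}$ and $G_{y}$ respectively.
Its center is $y$, and its log discrepancy with respect to $\varphi$ is at most $a$.
We have $v(I_{N})\geq bm$ and $v(\fm_{y})\geq1$.
Hence $v(\sigma)\geq bm$ and $v(\tau_{j})\geq bm$ for all $j$.
Therefore $\varphi+\psi$ is not lc at $y$.

Choose $\eta>0$ so small that
\begin{itemize}
\item
$(1-\eta)\varphi+\psi$ is not lc at any point of $P(\varphi)$, and
\item
$(1-\eta)\varphi$ is not lc at any point of $P\setminus P(\varphi)$.
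\end{itemize}
The weight $(1-\eta)\varphi$ is klt near $P(\varphi)$.
Let $c\in(0,1)$ be the largest of the lc thresholds of $\psi$ with respect to $(1-\eta)\varphi$ at the points of $P(\varphi)$, and put $\varphi'=(1-\eta)\varphi+c\psi$.
By \eqref{eqdegree} and the choice of $c$, we have $\varphi'\in\mathcal{W}$.
Moreover $P(\varphi')\subset P(\varphi)$ and $N(\varphi')\subset N'\subsetneq N$.
This contradicts the minimality of $N$.
\end{step}

\begin{step}\label{step3}
We claim that $R_{3}$ generates $k$-jets at every good point $x$, for every $k$.

The elements of $R_{2}$ vanishing to order at least $n+k$ at $x$ form a subspace of finite codimension.
Suppose that their common zero set contains an irreducible local analytic curve $Z$ through $x$.
Then $R_{2}|_{Z}$ is finite-dimensional.
On the other hand, $x$ is good, so all but countably many points of $Z$ are good.
This contradicts Step \ref{step2}.

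Hence finitely many elements $\sigma_{j}$ of this subspace have $x$ as an isolated common zero.
The weight $\varphi=\log\sum|\sigma_{j}|^{2}$ has degree $2$, the point $x$ is isolated in $\Nklt(\varphi)$, and
$$\cJ(\varphi)_{x}\subset\cJ(\fm_{x}^{n+k})=\fm_{x}^{k+1}.$$
The claim follows from Lemma \ref{leminterp} (1).
\end{step}

\begin{step}\label{step4}
We pass from good points to arbitrary points.

Fix $k\geq1$ and put $r=\binom{n+k}{n}$.
By Step \ref{step3}, there is an $r$-dimensional subspace $U\subset R_{3}$ which maps isomorphically onto the $k$-jets at some point.
The wedge product of the $k$-jets of a basis of $U$ is a non-zero holomorphic section $w$ of the pullback of the determinant of the jet bundle $J^{k}(\cO_{X}(3A))$.
A change of basis multiplies $w$ by a non-zero constant.
The jet bundle has a filtration with quotients $\Sym^{j}\Omega_{X}\otimes\cO_{X}(3A)$ for $0\leq j\leq k$, so its determinant is $3rA+\frac{rk}{n+1}K_{X}$.

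By the Cauchy estimates, the derivatives of order at most $k$ of an element of $U$ are $O(\delta^{-k})$.
Thus $s_{D}^{rk}w$ is a bounded section of $p^{*}\cO_{X}(M_{k})$, where
$$M_{k}=3rA+\frac{rk}{n+1}K_{X}+rkD.$$
There is a constant $c_{0}>0$, independent of $k$, such that $M_{k}\cdot A^{n-1}\leq c_{0}rk$.
Fix an integer $\lambda>2c_{0}+1$.

Suppose that $h_{x}(\lambda k)\leq r/2$ for some $x$.
Since $R_{3}$ is preserved by the deck transformations, the same inequality holds at every $x'\in p^{-1}(p(x))$.
For each such $x'$, there is then a basis of $U$ in which at least $r/2$ elements vanish to order greater than $\lambda k$ at $x'$.
Their derivatives of order at most $k$ vanish to order greater than $(\lambda-1)k$.
Computing $w$ in this basis, we see that it vanishes at $x'$ to order at least $(\lambda-1)kr/2$.
Lemma \ref{lemlelong} gives
$$\frac{(\lambda-1)kr}{2}\leq M_{k}\cdot A^{n-1}\leq c_{0}rk,$$
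which contradicts the choice of $\lambda$.
\end{step}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnef}]
Suppose that the image is finite.
After replacing $C$ by a finite cover, we may assume that the restriction of $g$ to $C^{\circ}=g^{-1}(V)$ lifts to $\tilde{g}\colon C^{\circ}\to\wV$.
The bundle $N_{g}$ is still nef.
Put $L=g^{*}\cO_{X}(3A)$.

Let $F^{j}\subset R_{3}$ be the space of sections vanishing to order at least $j$ at every point of $\tilde{g}(C^{\circ})$.
For $\sigma\in F^{j}$, the Taylor term of order $j$ is a well-defined holomorphic section $\theta(\sigma)$ of $g^{*}\Sym^{j}\Omega_{X}(\log D)\otimes L$ over $C^{\circ}$.
It is zero if and only if $\sigma\in F^{j+1}$.

We check that $\theta(\sigma)$ extends to $C$.
Near a point of $D$, take coordinates with $D=\{z_{1}\cdots z_{q}=0\}$ and trivialize $\cO_{X}(A)$.
Put $\zeta_{i}=\log z_{i}$ for $i\leq q$ and $\zeta_{i}=z_{i}$ for $i>q$.
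Consider the points of $\wV$ lying over a smaller coordinate neighborhood.
Each of them is the image of the center of a $\zeta$-polydisc of fixed radius which maps to $\wV$.
Since $\sigma$ is bounded, the Cauchy estimates bound its $\zeta$-derivatives of order $j$ uniformly at these points.
Up to constants, these derivatives are the coefficients of $\theta(\sigma)$ in the frame given by the monomials in $d\zeta_{1},\dots,d\zeta_{n}$.
So $\theta(\sigma)$ extends by the Riemann extension theorem.

Near a point where $\tilde{g}$ is an immersion, $\sigma$ belongs to the $j$-th power of the ideal of the corresponding smooth branch.
Hence $\theta(\sigma)$ takes values in the subbundle $\Sym^{j}N_{g}^{*}\otimes L$, and we obtain an injection
$$F^{j}/F^{j+1}\hookrightarrow H^{0}(C,\Sym^{j}N_{g}^{*}\otimes L).$$
The dual of $\Sym^{j}N_{g}^{*}$ is nef, so every invertible subsheaf of $\Sym^{j}N_{g}^{*}\otimes L$ has degree at most $\deg L$.
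A section of this bundle is therefore determined by its jet of order $\deg L$ at one point.
It follows that
$$\dim F^{j}/F^{j+1}\leq(\deg L+1)\,{\rm rank}\,\Sym^{j}N_{g}^{*}.$$
Let $x\in\tilde{g}(C^{\circ})$.
As $N_{g}$ has rank $n-1$, summing over $j\leq l$ gives
$$h_{x}(l)\leq\dim R_{3}/F^{l+1}\leq(\deg L+1)\binom{n-1+l}{n-1}=O(l^{n-1}).$$
This contradicts Lemma \ref{lemjets}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfamily}]
Any two points of $B$ lie on an irreducible curve.
After base change to its normalization, we may assume that $B$ is a smooth curve.
Then $V$ is normal.
Suppose that there are points $0,1\in B$ with
$$s:=\gamma(V_{0},\rho_{0})<\gamma(V_{1},\rho_{1}).$$
We may delete finitely many other points from $B$, so we assume that $\pi_{1}(B)$ is infinite.
Replace $\rho$ by $(\rho,f_{*})\colon\pi_{1}(V)\to\Gamma\times\pi_{1}(B)$.
The numbers $\gamma(V_{b},\rho_{b})$ do not change, and now every $\rho$-finite subvariety of $V$ lies in a fiber of $f$.

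First we reduce to the case where the relative dimension $d$ equals $s+1$.
Suppose that $d>s+1$, and let $H$ be a very general hyperplane section of $X$.
By Bertini's theorem, after shrinking $B$ around $\{0,1\}$, the family $H\to B$ has connected fibers and satisfies the same assumption (1) or (2) as $f$.
Let $b\in\{0,1\}$, and let $\sh_{b}$ and $\Sigma_{b}$ be given by Theorem \ref{thmsh} for $(V_{b},\rho_{b})$.
The set $\Sigma_{b}$ contains only countably many divisors, so $H\cap V_{b}\not\subset\Sigma_{b}$.
Therefore
$$\gamma(H\cap V_{b},\rho_{b})=\dim\sh_{b}(H\cap V_{b})=\min\{\gamma(V_{b},\rho_{b}),\,d-1\}.$$
This number is $s$ for $b=0$ and greater than $s$ for $b=1$.
Repeating the construction, we may assume that $d=s+1$.

Now $\rho_{1}$ is generically large.
So a very general point of $V_{1}$ lies on no positive-dimensional $\rho$-finite subvariety of $V$.
By Lemma \ref{lemspecial}, $\rho$ is generically large on $V$.
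On the other hand, the very general fibers of $\sh_{0}\colon V_{0}\dashrightarrow S$ are $\rho$-finite curves.
We show that they contradict Theorem \ref{thmnef}.

Assume (1).
Take a resolution $\mu\colon Y\to X_{0}$ such that the induced map $Y\to S$ is a morphism and $D_{Y}=\mu^{-1}(D_{0})$ is a simple normal crossing divisor.
Let $C$ be a very general fiber of $Y\to S$, and let $g\colon C\to X$ be the induced morphism.
The curve $C$ is smooth and meets $D_{Y}$ transversally at smooth points.
So its logarithmic normal bundle in $(Y,D_{Y})$ is $\cO_{C}^{\oplus s}$.
Let $N_{g}^{0}$ be its logarithmic normal bundle in $(X_{0},D_{0})$.
The differential
$$T_{Y}(-\log D_{Y})\to\mu^{*}T_{X_{0}}(-\log D_{0})$$
is an isomorphism at the generic point of $C$.
It induces a generically surjective map $\cO_{C}^{\oplus s}\to N_{g}^{0}$, so $N_{g}^{0}$ is nef.
Since the family is log smooth, the sequence
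$$0\to T_{X_{0}}(-\log D_{0})\to T_{X}(-\log D)|_{X_{0}}\to\cO_{X_{0}}\to0$$
is exact.
It gives an exact sequence $0\to N_{g}^{0}\to N_{g}\to\cO_{C}\to0$, so $N_{g}$ is nef.
Choose a smooth projective compactification of $X$ in which the complement of $V$ is a simple normal crossing divisor.
This does not affect $N_{g}$.
By Theorem \ref{thmnef}, the curve $g(C)\cap V$ is not $\rho$-finite, a contradiction.

Assume (2).
Then $\sh_{0}$ is a proper morphism on a dense open subset of $X_{0}$.
The singular locus of $X_{0}$ has dimension at most $s-1$, so it does not dominate $S$.
Hence a very general fiber $C$ is a smooth projective curve in the smooth locus of $X_{0}$, with trivial normal bundle in $X_{0}$.
By flatness, $f$ is smooth along $C$.
The normal bundle of $C$ in $X$ is an extension of $\cO_{C}$ by $\cO_{C}^{\oplus s}$, so it is nef.
Let $V'\to V$ be a resolution which is an isomorphism over the smooth locus.
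The pullback of $\rho$ to $V'$ is generically large.
Applying Theorem \ref{thmnef} to $C$ in a simple normal crossing compactification of $V'$, we again get a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thminv}]
It is enough to show that $\gamma(V_{b})$ is locally constant.
So we may assume that $B$ is a ball and that $X$ is embedded in $\mathbb{P}^{N}\times B$.
Write $D=D_{1}+\cdots+D_{q}$.
The tuples $(X_{b},D_{1,b},\dots,D_{q,b})$ define a holomorphic map from $B$ to a product of Hilbert schemes.
Its image lies in one connected component of the locally closed subscheme which parametrizes a smooth variety together with $q$ smooth divisors on it having simple normal crossings.
The universal family over this subscheme is log smooth, and any two points of a connected component are joined by a chain of images of smooth affine curves.
We may therefore assume that the family is algebraic and that $B$ is a smooth affine curve.

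Then $V=X\setminus D\to B$ is a topological fiber bundle and $\pi_{2}(B)=0$.
Hence $\pi_{1}(V_{b})\to\pi_{1}(V)$ is injective for every $b$.
If $\rho$ is the identity of $\pi_{1}(V)$, then $\gamma(V_{b},\rho_{b})=\gamma(V_{b})$.
The theorem now follows from Theorem \ref{thmfamily} (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsing}]
After base change we may assume that the base is a smooth affine curve.
As above, the fundamental group of each fiber injects into that of the total space.
Apply Theorem \ref{thmfamily} (2) with $\rho={\rm id}$.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thminv} also applies to the quotient of $\pi_{1}(V_{b})$ by the intersection of its finite index subgroups.
It applies as well to the orbifold fundamental group obtained by killing the $m_{i}$-th powers of the loops around $D_{i,b}$, for fixed integers $m_{i}$.
In both cases the kernel is preserved by the monodromy over the affine curve, so it is normal in $\pi_{1}(V)$, and we take for $\rho$ the quotient map.
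\end{rem}

\begin{rem}
In Theorem \ref{thmfamily} (1), the condition at the boundary cannot be replaced by the smoothness of $V\to B$ and the constancy of $\pi_{1}(V_{b})$.
Let $Z$ be a smooth ample divisor on an abelian threefold $T$, and let $V\to\mathbb{A}^{1}$ be the deformation of $T$ to the normal bundle of $Z$.
This morphism is smooth.
By the Lefschetz theorem, the projection to $T$ identifies the fundamental group of every fiber with $\mathbb{Z}^{6}$.
However, $\gamma(V_{b})=3$ for $b\neq0$ and $\gamma(V_{0})=2$.

It is also essential that $\rho$ be defined over an algebraic base.
Let $X\to B$ be a family of polarized abelian surfaces over a disc whose central fiber is a product $E\times E'$ of elliptic curves and whose very general fiber is simple.
For the projection $\rho\colon\pi_{1}(X)\to\pi_{1}(E)$, we have $\gamma(X_{0},\rho_{0})=1$, while $\gamma(X_{b},\rho_{b})=2$ whenever $X_{b}$ is simple.
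\end{rem}

\begin{thebibliography}{99}

\bibitem{as}
U.~Angehrn, Y.-T.~Siu, Effective freeness and point separation for adjoint bundles, Invent. Math. {\bf 122} (1995), 291--308.

\bibitem{campana}
F.~Campana, Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes, Bull. Soc. Math. France {\bf 122} (1994), 255--284.

\bibitem{claudon}
B.~Claudon, Invariance de la $\Gamma$-dimension pour certaines familles k\"ahl\'eriennes de dimension 3, Math. Z. {\bf 266} (2010), 265--284.

\bibitem{demailly}
J.-P.~Demailly, Estimations $L^{2}$ pour l'op\'erateur $\bar{\partial}$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 15} (1982), 457--511.

\bibitem{dmw}
Y.~Deng, C.~Mese, B.~Wang, Deformation openness of big fundamental groups and applications, preprint (2024).

\bibitem{eyssidieux}
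P.~Eyssidieux, Syst\`emes lin\'eaires adjoints $L^{2}$, Ann. Inst. Fourier {\bf 49} (1999), 141--176.

\bibitem{kollar93}
J.~Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, Invent. Math. {\bf 113} (1993), 177--215.

\bibitem{kollar95}
J.~Koll\'ar, {\em Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{lazarsfeld}
R.~Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{nr}
T.~Napier, M.~Ramachandran, The $L^{2}$ $\bar{\partial}$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds, J. Amer. Math. Soc. {\bf 11} (1998), 375--396.

\bibitem{nori}
M.~V.~Nori, Zariski's conjecture and related problems, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 16} (1983), 305--344.

\bibitem{okr}
B.~de Oliveira, L.~Katzarkov, M.~Ramachandran, Deformations of large fundamental groups, Geom. Funct. Anal. {\bf 12} (2002), 651--668.

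\bibitem{takayama}
S.~Takayama, Seshadri constants and a criterion for bigness of pseudo-effective line bundles, Math. Z. {\bf 243} (2003), 179--199.

\end{thebibliography}

\end{document}
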